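# A trichotomy for dp-minimal abelian groups, and the dp-minimal expansions of the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every dp-minimal abelian group, with arbitrary extra structure, is stable, valued, or locally ordered. We deduce Alouf's conjecture that every proper dp-minimal expansion of $(\mathbb Z,+)$ is Presburger arithmetic, defines a dense cyclic group order, or defines a generalized valuation. We also prove Alouf's conjecture on finitely generated abelian groups, and show that a dp-minimal expansion of an algebraically closed field is strongly minimal or defines a nontrivial valuation.

## 1. Introduction

Throughout, "definable" allows parameters. Tran and Walsberg [TW] study the question: what are the dp-minimal expansions of $(\mathbb Z,+)$? There are three basic kinds of proper expansion.

* Presburger arithmetic $(\mathbb Z,+,<)$, which has no proper dp-minimal expansion [ADHMS, Proposition 6.6].
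* The structures $(\mathbb Z,+,C_\alpha)$, where $\alpha$ is irrational and $C_\alpha$ is the cyclic order pulled back along $k\mapsto k\alpha\in\mathbb R/\mathbb Z$ [TW].
* The expansions by the relation $v(x)\le v(y)$ for a *generalized valuation* $v$. This means that $v(x)=\sup\{i:x\in B_i\}$ for a chain of subgroups $\mathbb Z=B_0>B_1>\cdots$ [AE, Cl].

Structures of the last two kinds can have further dp-minimal expansions [Wa, Cl].

Conant and Pillay [CP] proved that every proper dp-minimal expansion of $(\mathbb Z,+)$ is unstable. The strongest previous results are Alouf's. A dp-minimal expansion that does not eliminate $\exists^\infty$ is Presburger arithmetic [Al1], and one whose monster model satisfies $G^{00}\ne G^0$ defines some $C_\alpha$ [Al2]. Alouf conjectured the following theorem [Al2, Conjecture 1.1]. The remaining case was the one in which a valuation must be found.

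**Theorem A.** *Let $\mathcal Z$ be a proper dp-minimal expansion of $(\mathbb Z,+)$. Then exactly one of the following holds.*

1. *$\mathcal Z$ is interdefinable with $(\mathbb Z,+,<)$.*
2. *$\mathcal Z$ defines $C_\alpha$ for some irrational $\alpha$.*
3. *$\mathcal Z$ defines a generalized valuation.*

We derive this from a theorem about all dp-minimal abelian groups. Let $G$ be a sufficiently saturated expansion of an abelian group, and let $V\le G$ be a countable union of definable sets. A subset of $V$ is *bounded* if it lies in a definable subset of $V$. It is *locally definable* if its intersection with every definable subset of $V$ is definable. A homomorphism $\pi:V\to\mathbb R$ is *proper* if a subset of $V$ is bounded exactly when its image is bounded.

A **line** is such a group $V$ with a proper surjective homomorphism $\pi:V\to\mathbb R$. An **ordered line** is a line with a locally definable submonoid $T\subseteq\pi^{-1}[0,\infty)$ such that $T\cup -T=V$. In that case $H=T\cap -T$ is a definable subgroup, and $V/H$ is a linearly ordered group. Its intervals $[0,u]$, with their orders, are definable, and they are infinite when $\pi(u)>0$.

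**Theorem B.** *Let $G$ be a sufficiently saturated dp-minimal expansion of an abelian group. Then $G$ is unstable if and only if at least one of the following holds.*

* **(V)** *There is an infinite definable family of subgroups of $G$ that is linearly ordered by inclusion.*
* **(O)** *$G$ contains an ordered line.*

No topology or order is assumed, and the order in (O) is definable in $G$ itself, not just in its Shelah expansion.

In particular, an unstable $G$ interprets an infinite linear order. Whether every unstable NIP theory does so is a longstanding question. Positive answers were known for weakly VC-minimal theories [GL] and for $\omega$-categorical theories [Si2].

We give two more applications. The first was conjectured in the introduction of [Al1].

**Theorem C.** *A dp-minimal expansion of a finitely generated abelian group that does not eliminate $\exists^\infty$ defines an ordered subgroup isomorphic to $(\mathbb Z,+,<)$.*

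Simon and Walsberg [SW] proposed a trichotomy for dp-minimal expansions of fields: strongly minimal, valuational, or "almost o-minimal". They reduced it to the next statement.

**Theorem D.** *A dp-minimal expansion of an algebraically closed field is strongly minimal or defines a nontrivial valuation ring.*

Section 3 proves a covering lemma, which lets us compare the sizes of any two definable sets. Section 4 shows that instability gives infinitely many sizes, and that two different sizes yield a subgroup or a line. Section 5 shows that every line contains an ordered line. Section 6 contains the applications.

## 2. Conventions and standard facts

From now on $G$ is a sufficiently saturated and homogeneous dp-minimal expansion of an abelian group. Definable families are families of subsets of $G$. We write $kX=\{kx:x\in X\}$. A *copy* of $X$ is a set $t+X$ or $t-X$ with $t\in G$.

Facts (F1)–(F4) are standard; see [Si1].

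**(F1)** If two sequences are mutually indiscernible over a small set $B$, and $e\in G$, then one of them is indiscernible over $Be$. Consequently $G$ is NIP. Also, a definable family contains no arbitrarily large *grids*: pairwise disjoint $X_1,\dots,X_n$ and pairwise disjoint $Y_1,\dots,Y_n$ with all $X_i\cap Y_j\ne\emptyset$.

**(F2)** (Shelah.) If $G$ is unstable, some definable family contains an infinite chain under inclusion.

**(F3)** (VC theory.) Fix a definable family and $\varepsilon>0$.

* There is $k$ such that every finitely supported probability measure is approximated within $\varepsilon$, on all members of the family, by the empirical measure of a $k$-tuple from its support.
* For any finitely additive measure, an infinite sequence of members lying in one set of finite measure has two terms whose symmetric difference has measure less than $\varepsilon$.

**(F4)** (Baldwin–Saxl.) For a definable family of subgroups there is $b$ such that every finite intersection of members is the intersection of at most $b$ of those members.

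**(F5)** For every nonempty $Y\subseteq G$ there is a finitely additive $\mu:\mathcal P(G)\to[0,\infty]$, invariant under translations and $x\mapsto -x$, with $\mu(Y)=1$. Indeed, abelian groups are supramenable [Wg, Chapter 12], so one can normalize an invariant measure on $Y\cup -Y$, symmetrize and rescale.

**(F6)** Let $W\le G$ and $T\subseteq W$ be definable, and let $\mu$ be a translation-invariant finitely additive probability measure on $W$. Then $\mu(T\triangle(T-g))=0$ for all $g\in W^{00}$. This follows from [CS, Theorem 1.2]: types in the support of $\mu$ are f-generic, and hence $W^{00}$-invariant.

We also use an elementary fact. If $V$ is abelian, $q:V\to\mathbb Z$, and $q(x+y)-q(x)-q(y)$ is bounded, then the *homogenization* $x\mapsto\lim_k q(kx)/k$ is a homomorphism at bounded distance from $q$.

## 3. The covering lemma and sizes

For $X\subseteq G$ and $g\in G$, let $D_gX=X\triangle(X-g)$. This is the set of $x$ such that exactly one of $x$ and $x+g$ lies in $X$. We have
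$$D_{-g}X=D_gX+g,\qquad D_{g+h}X\subseteq D_gX\cup(D_hX-g),\qquad D_gD_hX\subseteq D_gX\cup(D_gX-h).\tag{1}$$
For definable $X$ and $A$, put
$$U_n(X,A)=\{g\in G: D_gX\text{ is covered by }n\text{ copies of }A\}.$$
This set is symmetric, contains $0$, and is definable uniformly in $X$ and $A$.

**Lemma 3.1 (covering lemma).** *For every definable family $\mathcal F$ there is $n$ with the following property. If $X,A\in\mathcal F$ and $a_1,\dots,a_n\in A$, then $a_p-a_q\in U_n(X,A)$ for some $p\ne q$. Consequently $A$ is covered by $n$ translates of $U_n(X,A)\cap(A-A)$.*

The proof is a shattering argument, in the spirit of Baldwin–Saxl and of Johnson's proof that the infinitesimals of a dp-minimal field form a group [Jo].

*Proof.* The second assertion follows from the first by taking a maximal subset of $A$ with no nonzero difference in $U_n(X,A)$.

Suppose the first assertion fails for every $n$. By compactness and Ramsey's theorem, there are $X,A$ definable over a small set $B$, and a $B$-indiscernible sequence in $A$, with the following property: for distinct terms $a,a'$, the set $D_{a'-a}X$ is not covered by finitely many copies of $A$.

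Fix $s\geq1$. We may take the sequence to consist of $s$ consecutive countably infinite blocks $I_1,\dots,I_s$. Let $a_k,a_k'$ be two terms of $I_k$. For $S\subseteq\{1,\dots,s\}$ put
$$t_S=\sum_{k\in S}(a'_k-a_k).$$

Fix $m\le s$. The set $Z=(X-a_m)\triangle(X-a_m')$ is a translate of $D_{a'_m-a_m}X$. By saturation it is not covered by countably many copies of $A$. So we can successively choose $x_0,x_1,\ldots\in Z$ such that
$$x_j-x_l+a\notin A\qquad\text{whenever }j\ne l,\ k\ne m,\ a\in I_k.\tag{2}$$
The blocks $I_k$ with $k\neq m$ are mutually indiscernible over $B'=Ba_ma_m'$. After extracting indiscernibles and applying an automorphism over $B'$, we may assume that these blocks together with $(x_j)$ are mutually indiscernible over $B'$. Condition (2) and the condition $x_j\in Z$ are preserved.

We claim that, for $b\in\{a_m,a_m'\}$ and $m\notin S$,
$$x_0+b+t_S\in X\iff x_0+b\in X.\tag{3}$$
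We use induction on $|S|$. Take $k\in S$, and put $t=b+t_{S\setminus\{k\}}$ and $e=x_0+a'_k$. The sequences $I_k$ and $(x_j)$ are mutually indiscernible over $Bt$. The second is not indiscernible over $Bte$, since $e-x_0\in A$ and $e-x_1\notin A$. By (F1), $I_k$ is indiscernible over $Bte$. Hence
$$e+t-a_k\in X\iff e+t-a_k'\in X.$$
These two elements are $x_0+b+t_S$ and $x_0+b+t_{S\setminus\{k\}}$. This proves (3).

Put $y_m=x_0+a_m$. If $m\notin S$, then (3) gives $y_m+t_S\in X\iff y_m\in X$. If $m\in S$, then $y_m+t_S=x_0+a'_m+t_{S\setminus\{m\}}$. In that case (3) and $x_0\in Z$ give $y_m+t_S\in X\iff y_m\notin X$.

Doing this for each $m$, we find that the translates $X-t_S$ shatter $\{y_1,\dots,y_s\}$. As $s$ was arbitrary, this contradicts NIP. ∎

We next define a fractional version of Haar's covering ratio. A *weight* is a nonzero, finitely supported, finite nonnegative measure $\nu$ on $G$. For any $X\subseteq G$, let $\|\nu\|_X$ be the largest $\nu$-measure of a copy of $X$. Define
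$$(X:Y)=\inf\{C\geq0:\ \|\nu\|_X\le C\|\nu\|_Y\text{ for all weights }\nu\}\in[0,\infty].$$
For nonempty $X$ and $Y$, this is the supremum of $\nu(X)/\|\nu\|_Y$ over weights supported in $X$.

The ratio is monotone and subadditive in $X$. It is unchanged when either set is replaced by a copy, and $(X:Z)\le(X:Y)(Y:Z)$ when both factors are finite. Write $X\lesssim Y$ if $(X:Y)<\infty$. The equivalence classes of this preorder are called **sizes**.

**Lemma 3.2.**

(a) *If $E\subseteq X$ has no nonzero difference in $Y-Y$, then $|E|\le(X:Y)$. Hence $X\lesssim Y$ implies $X\subseteq E+(Y-Y)$ for some finite $E\subseteq X$.*

(b) *For each definable family of nonempty sets and each $r\ge1$, there is a definable relation $R_r$ on the family such that*
$$(X:Y)\le r\ \Longrightarrow\ R_r(X,Y)\ \Longrightarrow\ (X:Y)\le 2r.$$

(c) *Let $X,A$ be definable with $X\not\lesssim A$. Then $V=\{g:D_gX\lesssim A\}$ is a subgroup, and $A\lesssim V\lesssim X$. In particular, the sizes of definable sets are linearly ordered.*

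*Proof.* (a) A copy of $Y$ contains at most one point of $E$, so counting measures on finite subsets of $E$ give the bound. For the second assertion, take $E$ maximal.

(b) Take $k$ from (F3) for the family of all copies of members, with $\varepsilon=1/(2r)$. Let $R_r(X,Y)$ say that for every $k$-tuple from $X$, some copy of $Y$ contains at least $k/r$ of its entries. The first implication is immediate. If $(X:Y)>2r$, there is a probability weight $\nu$ on $X$ with $\|\nu\|_Y<1/(2r)$, and a tuple approximating $\nu$ refutes $R_r(X,Y)$.

(c) By (1), $V$ is a subgroup. By Lemma 3.1, $A\lesssim V$. If $F\subseteq V$ is finite, then $\bigcup_{g\in F}D_gX\lesssim A$, so some $x\in X$ lies outside this union. Then $x+F\subseteq X$. Thus $(V:X)\le1$. ∎

The next lemma does not use saturation. It starts from Simon's observation that any two definable subgroups are comparable up to finite index.

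**Lemma 3.3.** *Let $\mathcal H$ be a definable family of subgroups of a dp-minimal abelian group. There is a definable family $(\tilde H)_{H\in\mathcal H}$ of subgroups, linearly ordered by inclusion, with $\tilde H$ of finite index in $H$. The construction commutes with group automorphisms that preserve $\mathcal H$.*

*Proof.* Let $H,K\in\mathcal H$. The cosets $h+K$ with $h\in H$ and $k+H$ with $k\in K$ form a grid. So one of $[H:H\cap K]$ and $[K:H\cap K]$ is at most a constant $n$ depending only on $\mathcal H$. Hence the relation
$$H\le^*K\iff[H:H\cap K]\le[K:H\cap K]$$
is definable and total.

It is also transitive. Suppose $H\le^*K\le^*L$. Then $[H:H\cap L]$ is finite. If $[L:H\cap L]$ is infinite, we are done. Otherwise the three groups are commensurable, and $\le^*$ compares their indices over $H\cap K\cap L$.

Put $\tilde H=\bigcap\{K\in\mathcal H:H\le^*K\}$. These groups form a chain, and $[H:\tilde H]\le n^b$ by (F4). ∎

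## 4. From instability to subgroups or a line

**Proposition 4.1.** *If $G$ is unstable, some definable family has infinitely many sizes.*

*Proof.* Suppose every definable family has finitely many sizes.

*Step 1. There are a definable subgroup $W$ and a definable $T\subseteq W$ such that both $T$ and $W\setminus T$ contain a translate of every finite subset of $W$.*

By (F2), some definable family contains a strictly increasing chain $(X_i)$ indexed by an $\aleph_1$-saturated dense order. Each set $X_j\setminus X_i$ with $i<j$ contains uncountably many disjoint sets of the same form. So there are sets $Y_0\supseteq Y_1\supseteq\cdots$ of this form, and measures $\mu_k$ as in (F5), with $\mu_k(Y_k)=1$ and $\mu_k(Y_{k+1})=0$.

The sizes of the $Y_k$ are eventually constant. Take three consecutive sets $X\supseteq A\supseteq A'$ of the same size. Then $X$ is not covered by finitely many translates of $A$, and we have a measure $\mu$ with $\mu(A)=1$ and $\mu(A')=0$.

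By Lemma 3.1, choose $U=U_n(A,A')$ with $A'\lesssim U$. Let $W$ be the group generated by $U$. By (1), $\mu(D_gA)=0$ for all $g\in W$. Therefore:
$$\text{for each finite }F\subseteq W,\text{ we have }x+F\subseteq A\text{ for }\mu\text{-almost all }x\in A.\tag{4}$$
In particular $W\lesssim A\lesssim U$. By Lemma 3.2(a), $W$ is a finite union of translates of $U-U$, so it is definable. Since $X\lesssim W$, the set $X$ meets only finitely many cosets of $W$.

Choose $c$ with $\mu(A\cap(c+W))>0$, and put $T=(A-c)\cap W$. By (4), $T$ contains a translate of each finite $F\subseteq W$. If $W\setminus T$ contained no translate of $F$, then $W\subseteq T-F$. Finitely many translates of $A$ would then cover $X$, which is false.

*Step 2. A contradiction.*

By Step 1, $W$ is infinite. Among $\{0\}$ and those sets $D_gT$, $g\in W$, that are strictly smaller in size than $W$, choose $E$ of largest size. Then $W\not\lesssim E$.

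The subgroup $W'=\{g\in W:D_gT\lesssim E\}$ has complement $\{g\in W:W\lesssim D_gT\}$ in $W$. By Lemma 3.2(b), both are countable unions of definable sets. By saturation, $W'$ is definable, and there is a constant $K$ with
$$(D_gT:E)\le K\qquad\text{for all }g\in W'.\tag{5}$$

We show that $W'$ has finite index. Let $g\in W\setminus W'$ and $C=(W:D_gT)$. For each set $\Phi$ in a Følner net of $W$, some copy of $D_gT$ contains at least $|\Phi|/C$ points of $\Phi$. Translating and reflecting these Følner sets, and taking a limit, gives an invariant probability measure on $W$ for which $D_gT$ has positive measure. By (F6), $g\notin W^{00}$. So the definable group $W'$ contains $W^{00}$ and has finite index.

Thus $W'\not\lesssim E$, and there is a weight $\nu$ with support $F\subseteq W'$ and $\nu(F)>K\|\nu\|_E$. Apply Step 1 to $F+R$, where $R$ is a set of representatives for $W/W'$. We obtain $x,y\in W'$ with $x+F\subseteq T$ and $y+F\subseteq W\setminus T$. Then $x+F\subseteq D_{y-x}T$, contradicting (5). ∎

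**Lemma 4.2.** *Let $\pi:V\to\mathbb R$ be proper. If its image is discrete, then $\ker\pi$ is definable. Otherwise $(V,\pi)$ is a line, and whenever a compact interval $I$ lies in an open interval $I'$, there is a definable set between $\pi^{-1}I$ and $\pi^{-1}I'$.*

*Proof.* Choose $r$ and a definable $Y$ with $\pi^{-1}[-1,1]\subseteq Y\subseteq\pi^{-1}[-r,r]$. The definable set $Y_k=\{x\in Y:kx\in Y\}$ lies between $\pi^{-1}[-1/k,1/k]$ and $\pi^{-1}[-r/k,r/k]$.

If the image is discrete, then $Y_k=\ker\pi$ for large $k$. Otherwise the image is dense, and finite unions of translates of the $Y_k$ give the required definable sets. Surjectivity then follows from saturation. ∎

**Proposition 4.3.** *Let $A,X$ be nonempty definable sets with $X\not\lesssim A$. Then there is a definable subgroup $H$ with $A\lesssim H\lesssim X$, or there is a line $V\lesssim X$.*

*Proof.* Assume there is no such $H$. Put
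$$|g|=(D_gX:A),\qquad B_r=\{g:|g|\le r\},\qquad V=\bigcup_rB_r.$$
By (1), $|\cdot|$ is symmetric and subadditive. By Lemma 3.2(b) and saturation, $V$ is a countable union of definable sets, and its bounded subsets are those contained in some $B_r$. By Lemma 3.2(c), $A\lesssim V\lesssim X$. Hence $V$ is not definable, so $|\cdot|$ is unbounded on $V$.

By Lemma 3.1, fix $n$ with $(A:B_n)\le n$, and put $s=2n$. Call a set *separated* if $|x-y|>s$ for all distinct $x,y$ in it.

*Step 1. If $h\in V$ and $|h|\ge8r>0$, then separated subsets of $B_r$ have at most $2n|h|$ elements.*

Put $Y=D_hX$. Choose a weight $\nu$ on $Y$ with $\nu(Y)\ge\frac12|h|\,\|\nu\|_A$. For $g\in B_r$, (1) gives
$$\nu(D_gY)\le2r\|\nu\|_A\le\nu(Y)/2.$$
So $y+g\in Y$ for at least half of the $y\in Y$, as measured by $\nu$. By averaging, for any weight $\lambda$ on $B_r$ there is $y$ with $\lambda(Y-y)\ge\lambda(B_r)/2$. Thus $(B_r:Y)\le2$, and so $(B_r:B_n)\le2n|h|$. Now apply Lemma 3.2(a).

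In particular, every bounded set $Z$ lies in $E+B_s$ for some finite $E\subseteq Z$.

*Step 2. Some cyclic subgroup $\mathbb Zg\le V$ is unbounded.*

Choose a symmetric definable $U$ with $B_s\subseteq U\subseteq V$. Choose a finite $F\subseteq V$ with $U+U\subseteq U+F$. Then $\langle U\rangle\subseteq U+\langle F\rangle$. If all cyclic subgroups were bounded, $\langle U\rangle$ would be bounded. It would then be a finite union of translates of $U$, and hence definable. Since $A\lesssim\langle U\rangle\lesssim X$, this contradicts our assumption.

*Step 3. $V=\mathbb Zg+B_R$ for some $R$.*

The numbers $|kg|$, $k\geq0$, meet every interval $[t,t+|g|]$ with $t\ge0$. This has two consequences for $r\ge1$, with constants $K,c>0$ independent of $r$.

* By Step 1, separated subsets of $B_r$ have at most $Kr$ elements.
* The set $\mathbb Zg\cap B_r$ has a separated subset with at least $cr$ elements.

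Suppose $x_1,\dots,x_m\in V$ satisfy $x_i-x_j\notin\mathbb Zg+B_s$ for $i\ne j$. Translating the latter separated set by the $x_i$ gives $mcr\le K(r+\max_i|x_i|)$ for all $r\geq1$. So $m\le K/c$. Taking $m$ maximal proves the claim.

*Step 4. Each set $N_r=\{k\in\mathbb Z:|kg|\le r\}$ is finite.*

This is Weil's argument for monothetic groups. We may assume $r\ge2s$. By Step 1, there are $k_1,\dots,k_m$ such that each $k\in N_r$ satisfies $|(k-k_i)g|\le s$ for some $i$.

If $N_r$ were infinite, there would be $l>\max_i|k_i|$ with $|lg|\le s$. For each $k\in N_r$, the corresponding number $k-k_i+l$ would lie in $N_r\cap(k,k+2l]$. So $N_r$ would have bounded gaps, and $\mathbb Zg$ would be bounded. This contradicts Step 2.

*Step 5. The line.*

For each $x\in V$, choose $q(x)\in\mathbb Z$ with $|x-q(x)g|\le R$. By Step 4, $q(x+y)-q(x)-q(y)$ is bounded, and a subset of $V$ is bounded exactly when its image under $q$ is bounded. So the homogenization $\pi$ of $q$ is proper.

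If $\pi$ had discrete image, $\ker\pi$ would be definable, and finitely many of its cosets would cover $B_n$. Then $A\lesssim\ker\pi\lesssim X$, contrary to our assumption. By Lemma 4.2, $(V,\pi)$ is a line. ∎

## 5. Every line contains an ordered line

Let $(V,\pi)$ be a line. For $k\geq1$, the subgroup $kV$ is a line under the restriction of $\pi$. Every definable subgroup of $V$ lies in $\ker\pi$, since its image is bounded.

For $I\subseteq\mathbb R$, "over $I$" means "on $\pi^{-1}I$". A set is *full* over $I$ if it contains $\pi^{-1}I$, and *empty* over $I$ if it is disjoint from $\pi^{-1}I$. A subset of $G$ is a *half-line in $V$* if, for some $r$, it is empty over $(-\infty,-r)$ and full over $(r,\infty)$.

A subset of $V$ is *periodic* if it is a union of cosets of $kV$ for some $k\ge1$. Every such coset maps onto $\mathbb R$. Hence two periodic sets that agree over a nonempty interval are equal.

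For $X\subseteq G$, let $\Sigma_V(X)$ be the set of real numbers that have no neighbourhood over which $X$ agrees with a periodic set.

**Lemma 5.1.** *If $X$ is definable, then $\Sigma_V(X)$ is finite. Over each component of its complement, $X$ agrees with a single periodic set.*

*Proof.* The second assertion follows from the uniqueness just noted and from connectedness. For the first, we begin by constructing a definable family of small sets of positive measure.

Choose $r$ and a definable $Y$ with $\pi^{-1}[-1,1]\subseteq Y\subseteq\pi^{-1}[-r,r]$. Take $\mu$ as in (F5) with $\mu(Y)=1$. Bounded sets are covered by finitely many translates of $Y$, so they have finite measure. Put $d(g)=\mu(D_gY)$.

If $d(g)<1/l$ for an integer $l\ge1$, then $d(g)<1$ and $d(lg)<1$. Hence $g$ and $lg$ lie in $Y-Y$. Therefore
$$d(g)<1/l\ \Longrightarrow\ g\in V\text{ and }|\pi(g)|\le2r/l.\tag{6}$$
Apply (F3) to translates of $Y$ by elements of $Y$ with distinct $\pi$-values. We obtain elements $h\in V\setminus\ker\pi$ with $d(h)$ arbitrarily small. By (6), these have $d(h)>0$.

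Take $n_0$ from Lemma 3.1 for the family consisting of $Y$ and all $D_hY$. Put $A_h=U_{n_0}(Y,D_hY)$. Then $d\le n_0d(h)$ on $A_h$, and $\mu(A_h)\ge d(h)/n_0$. So for every $\varepsilon>0$, the definable family $(A_h)_{h\in G}$ has a member of positive measure inside $\pi^{-1}(-\varepsilon,\varepsilon)$.

Now take $n$ from Lemma 3.1 for the family consisting of $X$ and all $A_h$. Suppose $b_0,\dots,b_n\in\Sigma_V(X)$ are distinct. Choose $\varepsilon>0$ so that they are more than $12\varepsilon$ apart. Choose $A=A_h\subseteq\pi^{-1}(-\varepsilon,\varepsilon)$ of positive measure. Put
$$O_i=\pi^{-1}(b_i-5\varepsilon,b_i+5\varepsilon),\qquad T_i=\{g\in A-A:D_gX\cap O_i=\emptyset\}.$$
A copy of $A$ meets at most one $O_i$. Hence $U_n(X,A)\cap(A-A)\subseteq\bigcup_iT_i$. By Lemma 3.1, $\mu(T_i)>0$ for some $i$.

Choose $L\geq1$ with $(L+1)\mu(T_i)>\mu(\pi^{-1}(-3\varepsilon,3\varepsilon))$, and put $k=L!$. Let $g\in V$ satisfy $|\pi(kg)|<\varepsilon$. The sets $T_i+lg$, for $0\le l\le L$, cannot be pairwise disjoint. So $lg=t-t'$ for some $1\le l\le L$ and $t,t'\in T_i$.

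If $|\pi(x)-b_i|<3\varepsilon$, then $x-t'\in O_i$, and therefore
$$x\in X\iff x-t'\in X\iff x+lg\in X.$$
Iterating $k/l$ times gives $x\in X\iff x+kg\in X$ whenever $|\pi(x)-b_i|<\varepsilon$. Thus $X$ agrees with a union of cosets of $kV$ over $(b_i-\varepsilon/2,b_i+\varepsilon/2)$. This contradicts $b_i\in\Sigma_V(X)$. ∎

The next lemma says that, if no order can be defined, some boundary point splits into at least two at a smaller scale.

**Lemma 5.2.** *Suppose the line $(V,\pi)$ contains no ordered line. Let $X$ be a definable set that is full over one nonempty open interval and empty over another. Then there are $c\in V$ and a line $(V',\pi')$ with $V'\subseteq\ker\pi$ such that:*

(i) *$X-c$ is a half-line in $V'$, and $|\Sigma_{V'}(X-c)|\ge2$;*

(ii) *for every definable subgroup $H\le V$, there is $k\ge1$ with $kH\subseteq\ker\pi'$.*

*Proof.* It suffices to prove the lemma with $V$ replaced by some $kV$. By Lemma 5.1, we may therefore assume that $X$ is full or empty over each component of the complement of a finite set. Both cases occur. After changing the sign of $\pi$ if necessary, there is $b$ such that $X$ is empty just to the left of $b$ and full just to the right. Put
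$$Q=\pi^{-1}(b,\infty)\cup(X\cap\pi^{-1}(b)),\qquad S=\{g\in V:Q+g\subseteq Q\}.$$

The set $Q$ agrees with $X$ near $b$, so it is locally definable by Lemma 4.2. The set $S$ is a submonoid with
$$\pi^{-1}(0,\infty)\subseteq S\subseteq\pi^{-1}[0,\infty).$$
It is locally definable: for $g$ in a bounded set, the inclusion $Q+g\subseteq Q$ need only be tested on a bounded part of $Q$.

Write $x\le y$ if $y-x\in S$. This is a translation-invariant preorder on $V$. Let $I=V\setminus(S\cup-S)$ be the set of elements incomparable with $0$. It is a symmetric definable subset of $\ker\pi$.

For a definable subgroup $H\le V$ and $m\ge1$, the set $\{g\in V:mg\in S+H\}$ is a locally definable monoid between $S$ and $\pi^{-1}[0,\infty)$. It cannot make $V$ an ordered line. Hence:
$$\text{there is }g\in I\text{ such that neither }mg\text{ nor }-mg\text{ lies in }S+H.\tag{7}$$

*Construction of $V'$.* Put $I_0=I\cup\{0\}$ and
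$$B=\{x\in V:i\le x\le j\text{ for some }i,j\in I_0\}.$$
This is a symmetric definable subset of $\ker\pi$ containing $I_0$. By (7), the group $\langle B\rangle$ is not definable. Choose $u\in\langle B\rangle\setminus(B+B)$. Since $u\notin I$, we may assume $u\ge0$.

For $i\in I_0$, we have $u-i\notin B$, so $u$ and $i$ are comparable. We cannot have $u\le i$, since that would put $u$ in $B$. Thus $u\not\le0$ and $I\subseteq[-u,u]$. Define
$$V'=\bigcup_n[-nu,nu]\subseteq\ker\pi.$$
This is a subgroup, and each interval in the union is definable.

For $x\in V'$, there is a largest integer $q(x)$ with $q(x)u\le x$, because $u\ge0$ and $u\not\le0$. The element $x-(q(x)+1)u$ lies in $-S\cup I$, so it is at most $u$. Hence
$$q(x)u\le x\le(q(x)+2)u.$$
It follows that $0\le q(x+y)-q(x)-q(y)\le4$. The homogenization $\pi'$ of $q$ is order-preserving and proper, and it satisfies $\pi'(u)=1$ and $q\le\pi'\le q+2$. In particular,
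$$\pi'(x)\ge2\Rightarrow x\ge0,\qquad\pi'(x)\ge3\Rightarrow x\ge u.\tag{8}$$
If $\pi'$ had discrete image, then $H=\ker\pi'$ would be definable, and (8) would contradict (7) for large $m$. So $(V',\pi')$ is a line.

*Proof of (ii).* Let $H\le V$ be definable, and suppose $h\in H\setminus\ker\pi'$. We find $h'\in H$ with $h'\ge u$.

If $h\in V'$, a suitable multiple of $h$ works, by (8). If $h\notin V'$, then $h\notin I$, so we may assume $h\ge0$. Also $h-u\notin I$, and $h\le u$ would imply $h\in V'$. So $h\ge u$.

Now every $g\in I$ satisfies $g\ge-u\ge-h'$. Thus $I\subseteq S+H$, contradicting (7).

*Proof of (i).* If $\pi'$ vanished on $I$, it would vanish on $B$, and hence at $u$. So there is $g\in I$ with $\pi'(g)>0$. Since $g\notin S$, there is $c\in Q$ with $c+g\notin Q$. As $\pi(g)=0$, we must have $\pi(c)=b$. Therefore $X$ and $Q$ agree on $c+V'$.

The set $Q-c$ contains $S$ and is disjoint from $g-S$. By (8), $X-c$ is a half-line in $V'$. Put $\Sigma=\Sigma_{V'}(X-c)$. By Lemma 5.1, $\Sigma$ is finite and nonempty, and $X-c$ is empty over $(-\infty,\min\Sigma)$ and full over $(\max\Sigma,\infty)$. Since $0\in X-c$ and $g\notin X-c$, we obtain
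$$\min\Sigma\le0<\pi'(g)\le\max\Sigma.\qquad∎$$

**Proposition 5.3.** *Every line contains an ordered line.*

*Proof.* Suppose the line $(V_0,\pi_0)$ does not. Fix a definable $X$ with $\pi_0^{-1}[-1,1]\subseteq X\subseteq V_0$. Repeated use of Lemma 5.2 gives lines $(V_i,\pi_i)$ and elements $c_i$, for $i\ge1$, with these properties:

* $V_{i+1}\subseteq\ker\pi_i$ and $c_{i+1}\in c_i+V_i$.
* $X_i=X-c_i$ is a half-line in $V_i$, and $\Sigma_i=\Sigma_{V_i}(X_i)$ has at least two points.
* If $i<j$ and $H\le V_i$ is definable, then $kH\subseteq\ker\pi_j$ for some $k\ge1$.

Choose $b_i\in\Sigma_i$ different from $\pi_i(c_{i+1}-c_i)$. Put $F_i=c_i+\pi_i^{-1}(b_i)$.

*Claim 1. If $i<j$ and $g\in V_j\setminus\ker\pi_j$, then $D_gX$ meets $F_i$.*

Let $k$ be a common period of the periodic sets that Lemma 5.1 gives for $X_i$ in $V_i$. Choose $\varepsilon>0$ so that $b_i$ is the only point of $\Sigma_i$ within $3\varepsilon$ of $b_i$. Choose definable sets $O$ and $U$ with
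$$\pi_i^{-1}[b_i-\varepsilon,b_i+\varepsilon]\subseteq O\subseteq\pi_i^{-1}(b_i-2\varepsilon,b_i+2\varepsilon),\qquad\ker\pi_i\subseteq U\subseteq\pi_i^{-1}(-\varepsilon/k,\varepsilon/k).$$
Consider the definable set $H=\{h\in U:D_{kh}X_i\cap O=\emptyset\}$.

If $h\in H$, then $X_i$ and $X_i-kh$ agree near $b_i$. So $b_i+k\pi_i(h)\in\Sigma_i$, which forces $\pi_i(h)=0$. Conversely, for $h\in\ker\pi_i$, periodicity gives $D_{kh}X_i\cap O\subseteq\pi_i^{-1}(b_i)$. Hence
$$H=\{h\in\ker\pi_i:\ X\cap F_i\text{ is invariant under translation by }kh\}.$$
So $H$ is a definable subgroup of $V_i$. If $D_gX$ missed $F_i$, then $g$ would lie in $H$. Some positive multiple of $g$ would then lie in $\ker\pi_j$, which is false. This proves the claim.

Let $W_j$ be the set of $g\in G$ such that $D_gX$ meets only finitely many cosets of $V_j$. By (1), it is a subgroup.

*Claim 2. If $i<l<j$, $y\in F_i$ and $y'\in F_l$, then $y-y'\notin W_j$.*

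We have $y'\in c_{i+1}+V_{i+1}$. So $w=y-y'$ lies in $V_i$, and $\pi_i(w)\ne0$ by the choice of $b_i$. Since $X_i$ is a half-line, $D_{mw}X_i$ is full over a nonempty open interval of the line $V_i$ for large $m$. It therefore meets infinitely many cosets of $\ker\pi_i\supseteq V_j$. Thus $mw\notin W_j$, proving the claim.

Take $n_0$ from Lemma 3.1 for the family consisting of $X$ and all $D_hX$. Put $A_h=U_{n_0}(X,D_hX)$. Then take $n$ from Lemma 3.1 for the family consisting of $X$ and all $A_h$. Set $j=n+2$.

Apply Lemma 3.1 to $X$ and a definable subset of $V_j$ with infinite $\pi_j$-image, using points with distinct $\pi_j$-values. This gives $h\in V_j\cap W_j$ with $\pi_j(h)\ne0$. After replacing $h$ by a large multiple, we may assume that $D_hX-c_j$ is full over a nonempty open interval of the line $V_j$.

Since $h\in W_j$, we have $A_h\subseteq W_j$. Since finitely many translates of $A_h$ cover $D_hX$, the set $A_h$ contains $n$ points whose pairwise differences lie in $V_j\setminus\ker\pi_j$. For one such difference $g$, the set $D_gX$ is covered by $n$ copies of $A_h$, and hence by $n$ cosets of $W_j$.

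But by Claims 1 and 2, $D_gX$ contains points of $F_1,\dots,F_{n+1}$ lying in $n+1$ different cosets of $W_j$. This is a contradiction. ∎

**Proof of Theorem B.** Each of (V) and (O) gives an interpretable infinite linear order, and so implies instability.

Conversely, suppose $G$ is unstable. By Proposition 4.1, Lemma 3.2(b) and (c), and Ramsey's theorem, there are uniformly defined nonempty sets $A_0,A_1,\ldots$ of strictly increasing sizes whose parameters form an indiscernible sequence.

Apply Proposition 4.3 to $A_0$ and $A_1$. If it gives a line, then (O) holds by Proposition 5.3. Otherwise it gives a definable subgroup $H$ with $A_0\lesssim H\lesssim A_1$. Applying automorphisms, we obtain uniformly definable subgroups $H_i$ with $A_{2i}\lesssim H_i\lesssim A_{2i+1}$. These have distinct sizes. Passing to a subgroup of finite index does not change size, so Lemma 3.3 gives (V). ∎

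## 6. Applications

### Proof of Theorem C

Let $M$ be the given structure and $G$ its monster model. Some definable family in $M$ contains finite sets $A_k,X_k$ with $|A_k|\ge k$ and $|X_k|\ge k|A_k|$. Let the parameters of $(A,X)$ realize a nonprincipal ultralimit of their types over $M$. Then $A$ is infinite, and $X\not\lesssim A$ by Lemma 3.2(b).

Any definable $Y\lesssim X$ is covered by finitely many translates of $X-X$. So any first-order property of $Y$ is shared by some *finite* subset of $M$ defined by the same formula. Finite subgroups of $M$ have bounded order. Hence every definable subgroup $H\lesssim X$ is finite.

Propositions 4.3 and 5.3 now give an ordered line $V\lesssim X$, and $T\cap-T$ is finite. Choose $t\ge1$ with $tM$ torsion-free. Replacing $V$ by $tV$, we may assume that $V\subseteq tG$ and that $V$ is linearly ordered.

Let $J=[0,u]$ with $\pi(u)>0$. Then $J$ is infinite, and the relation $y-x\in J$ linearly orders $J$ with least element $0$. So a single definable family $\mathcal J$ in $M$ contains arbitrarily large finite sets $J\subseteq tM$ with this property. If $g$ is the second element of such a set, then $x-g\in J$ for all $x\in J\setminus\{0\}$. Hence $J$ is a progression $\{0,g,\dots,Lg\}$.

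Take $n$ from Lemma 3.1 for $\mathcal J$. Fix one of these progressions $J_0$ with more than $n$ elements. For any other such $J$, there is a nonzero $d\in J_0-J_0$ with $|D_dJ|\le n|J_0|$. If $|J|>n|J_0|$, then $d\in J-J$, so $d$ is a multiple of the step of $J$. In the free abelian group $tM$, this leaves finitely many possible steps. So one step $g$ occurs for arbitrarily long progressions in $\mathcal J$.

Let $m\ge2$ be a multiple of the order of the torsion subgroup of $M/\mathbb Zg$. Consider the members $J$ of $\mathcal J$ such that
$$-g\notin J\qquad\text{and}\qquad J\subseteq\{0,g,\dots,(m-1)g\}+mJ.$$
They form a definable family, which includes our progressions with step $g$.

The image of such a $J$ in $M/\mathbb Zg$ lies in $\bigcap_km^k(M/\mathbb Zg)=0$, so $J\subseteq\mathbb Zg$. If $-lg\in J$ with $l\ge2$, then $-\lceil l/m\rceil g\in J$. Iterating would give $-g\in J$. So $J\subseteq\mathbb Ng$.

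The union of this family is therefore $\mathbb Ng$. It defines the ordered subgroup $\mathbb Zg$. ∎

### Proof of Theorem A

By Kronecker's theorem, any two of the following produce arbitrarily large grids: long intervals, $C_\alpha$-arcs, and cosets from an infinite chain of subgroups. So the three cases are mutually exclusive, by (F1).

Suppose $\mathcal Z$ has an infinite definable family of subgroups. Discard the zero subgroup. The indices of the remaining members are finite and unbounded, so Lemma 3.3 gives an infinite definable chain of nonzero subgroups. Adding $\mathbb Z$ gives a chain $B_0>B_1>\cdots$. The associated relation $v(x)\le v(y)$ says that every member containing $x$ contains $y$, so it is definable. This is case 3.

Suppose instead that every definable family of subgroups is finite. Then the same holds in the monster model $G$, and every definable subgroup of $G$ is $kG$ for some $k\ge0$. By [CP], $G$ is unstable. Theorem B gives an ordered line $V$. The subgroup $T\cap-T$ has infinite index, so it is zero.

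If $\mathcal Z$ defines $<$, we are in case 1 by [ADHMS]. By Theorem C, we may therefore assume that $\mathcal Z$ eliminates $\exists^\infty$.

Take $u\in V$ with $\pi(u)>0$. Put $J=[0,u)$, with its order given by $y-x\in J$. Give $\Gamma=\mathbb Z\times J$ the lexicographic order and the addition
$$(k,x)+(l,y)=\begin{cases}(k+l,\ x+y)&\text{if }x+y\in J,\\(k+l+1,\ x+y-u)&\text{otherwise.}\end{cases}$$
This is an ordered abelian group with zero $(0,0)$, since $(k,x)\mapsto ku+x$ identifies it with $V$.

That these rules define an ordered abelian group is a first-order condition on $J$ and $u$. Indeed, the axioms are invariant under shifts of the integer coordinates, and every carry is $0$ or $1$, so there are only finitely many cases to express. By elementarity and elimination of $\exists^\infty$, there are an infinite definable $J\subseteq\mathbb Z$ and $u\in\mathbb Z$ satisfying this condition. From now on $\Gamma$ denotes the ordered group built from these.

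The map $\varphi:\Gamma\to\mathbb Z$ given by $\varphi(k,x)=ku+x$ is a homomorphism, with image $m\mathbb Z$ for some $m\geq1$. It is not injective, since $\Gamma$ has an infinite bounded interval and an ordered cyclic group has none.

The kernel of $\varphi$ has at most one element with any given first coordinate. So it has a least positive element $w$, whose first coordinate is positive. The multiples of $w$ are cofinal in $\Gamma$, and hence $\ker\varphi=\mathbb Zw$.

Thus $m\mathbb Z\cong\Gamma/\mathbb Zw$ carries the cyclic group order induced by the bijection $\varphi:[0,w)\to m\mathbb Z$. The interval $[0,w)$ lies in finitely many of the sets $\{k\}\times J$, so this cyclic order is definable. Pulling back along $x\mapsto mx$ gives a definable cyclic group order on $\mathbb Z$.

By [TW], every cyclic group order on $\mathbb Z$ is either some $C_\alpha$ or one of the two induced by the usual order, and the latter two define $<$. So we are in case 1 or case 2. ∎

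**Corollary 6.1.**

(a) *Every proper dp-minimal expansion of $(\mathbb Z,+)$ that eliminates $\exists^\infty$ defines a nondiscrete Hausdorff group topology.*

(b) *No structure lies strictly between $(\mathbb Z,+)$ and $(\mathbb Z,+,C_\alpha)$.*

Part (a) is [Wa, Conjecture 1]. Part (b) answers a question in the last section of the 2017 version of [TW].

*Proof.* Part (a) is immediate from Theorem A.

For (b), a reduct of $(\mathbb Z,+,C_\alpha)$ defines neither $<$ nor a generalized valuation, since the three cases are exclusive. So if it properly expands $(\mathbb Z,+)$, it defines some $C_\beta$. By [TW], definability of $C_\beta$ from $C_\alpha$ forces $\beta\in\mathbb Q\alpha+\mathbb Q$, and then $C_\alpha$ is definable from $C_\beta$. ∎

### Proof of Theorem D

The existence of a nontrivial definable valuation ring is preserved by elementary equivalence. So we may assume that the field $K$ is a monster model. Suppose $K$ is not strongly minimal. By Johnson [Jo], it has a definable nondiscrete Hausdorff field topology, and so it is unstable. Apply Theorem B to its additive group.

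Suppose (V) holds. By saturation, there is an infinite proper definable subgroup $H$. Apply Lemma 3.3 to the family $\{aH:a\in K^\times\}$. By equivariance, the groups $a\tilde H$ form a chain. Hence the definable ring
$$\mathcal O=\{a\in K:a\tilde H\subseteq\tilde H\}$$
contains $a$ or $a^{-1}$ for each $a\ne0$. It is a proper subring, since $\tilde H$ is neither $0$ nor $K$. So $\mathcal O$ is a nontrivial valuation ring.

It remains to show that $K$ contains no line. Suppose $(V,\pi)$ is one. Let $i^2=-1$, and choose a definable $Y$ with $\pi^{-1}[-1,1]\subseteq Y\subseteq V$.

By Lemma 3.2(c), either $Y\lesssim iY$ or $iY\lesssim Y$. Multiplying by $i$ shows that the first implies the second. By Lemma 3.2(a), $iY$ is therefore covered by some number $L$ of translates of $Y-Y$.

If $|\pi(g)|\le1/L$, two of $0,ig,\dots,Lig$ lie in the same translate. So, with $k=L!$, the element $kig$ lies in a fixed bounded subset of $V$. Such elements $g$ generate $V$. Hence $\psi(g)=kig$ is an endomorphism of $V$, and $\pi\circ\psi$ is bounded on $\pi^{-1}[-1/L,1/L]$.

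It follows that $\pi\circ\psi$ vanishes on $\ker\pi$ and induces a continuous endomorphism of $\mathbb R$. So $\pi\circ\psi=\lambda\pi$ for some real $\lambda$. But $\psi^2=-k^2$ gives $\lambda^2=-k^2$, a contradiction. ∎
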